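\documentclass{article}

\usepackage[letterpaper,margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\1{\mathbf{1}}
\renewcommand{\P}{\mathbb{P}}
\def\eps{\varepsilon}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Cov}{Cov}

\title{Draws in the percolation game on the oriented lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

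\begin{abstract}
  We study the percolation game on $\Z^d$.
  Every site is independently a trap, a target or open, with probabilities $p$, $q$ and $1-p-q$.
  Two players, who see the whole board, take turns increasing one coordinate of a token by one.
  Whoever steps on a trap loses, and whoever steps on a target wins.
  Holroyd, Marcovici and Martin proved that there are no draws for $d=2$ and $p+q>0$, and conjectured that draws occur for every $d\ge3$ when $q=0$ and $p$ is small.
  We prove this conjecture, also allowing targets and more general moves.
  For large $d$ we locate the transition throughout the parameter space: it takes place when $d(1-p-q)(1-q)^{d-1}$ is within $d^{-1/10}$ of $e$.
  We also find the limit of the normalized draw probability.

  The proofs combine a Peierls argument for min-max recursions with Toom's contours.
  For large $d$, where almost every site may be a trap, the argument is applied to local averages of the outcomes.
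\end{abstract}

\section{Introduction}

Let $p,q\ge0$ with $p+q<1$.
Declare each site of $\Z^d$, independently, to be a \textbf{trap} with probability $p$, a \textbf{target} with probability $q$, and \textbf{open} otherwise.
In the \textbf{percolation game}, a token starts at the origin, and two players take turns moving it from its current site $x$ to one of $x+e_1,\dots,x+e_d$.
A player who moves to a trap loses, a player who moves to a target wins, and otherwise play continues.
The type of the starting site is ignored, and the types of all sites are known to both players.
The game is a \textbf{draw} if neither player has a winning strategy.
We write $D_d(p,q)$ for the probability of a draw.
The case $q=0$ is called the \textbf{trapping game}, and the case $p=0$ is called the \textbf{target game}.

Holroyd, Marcovici and Martin \cite{HMM} proved that $D_2(p,q)=0$ whenever $p+q>0$.
They conjectured that for every $d\ge3$ the trapping game has draws when $p$ is small.
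Our first result confirms this, and our second determines where draws occur when $d$ is large.
The relevant parameter for the latter is
\[ \Lambda := d\,(1-p-q)(1-q)^{d-1}. \]

\begin{thm}\label{thm:draws}
  Fix $d\ge3$. There is a constant $C_d$ such that $D_d(p,q)\ge 1-C_d(p+q)$ for all $p,q$.
  In particular, draws have positive probability when $p$ and $q$ are small enough.
\end{thm}

\begin{thm}\label{thm:threshold}
  There is $d_0$ such that the following holds for all $d\ge d_0$ and all $p,q$.
  \begin{enumerate}[nosep,label=(\roman*)]
  \item If $\Lambda\le e-d^{-1/10}$, then $D_d(p,q)=0$.
  \item If $\Lambda\ge e+d^{-1/10}$, then $D_d(p,q)>0$.
  \end{enumerate}
\end{thm}

Thus draws appear in the trapping game when the density of open sites reaches $(e+o(1))/d$, and they persist at all higher densities.
In the target game, they disappear when the density of targets reaches $(\log d-1+o(1))/d$.
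The two theorems together also give a single $p_0>0$ such that the trapping game has draws for all $p\le p_0$ and all $d\ge3$.

The role of dimension three in Theorem~\ref{thm:draws} comes from the fact that a segment has a center of symmetry and a triangle does not.
To make this precise, let $M\subset\Z^d$ be a \textbf{move set}, by which we mean a finite non-empty set on which some linear functional is positive.
Consider the game in which the token moves from $x$ to a site of $x+M$, and let $D_M(p,q)$ be its draw probability.
We say that $M$ is \textbf{balanced} if, for some non-zero $z\in\R^d$, the image of the convex hull $\conv M$ in $\R^d/\R z$ is symmetric about the origin.

\begin{thm}\label{thm:general}
  Let $M$ be a move set which is not balanced.
  There is a constant $C_M$ such that $D_M(p,q)\ge1-C_M(p+q)$ for all $p,q$.
\end{thm}

Suppose that $M$ lies in an affine hyperplane which misses the origin.
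If $z$ is parallel to this hyperplane, the image of $\conv M$ misses the origin.
For any other $z$, the quotient map is an affine bijection on the hyperplane.
Hence such an $M$ is balanced exactly when $\conv M$ has a center of symmetry.
For $M=\{e_1,\dots,e_d\}$ this happens only if $d\le2$, so Theorem~\ref{thm:draws} is a special case of Theorem~\ref{thm:general}.

Our last result gives the asymptotic probability of a draw.
For $\lambda\in[0,\infty)$, let $\alpha(\lambda)$ be the largest solution in $[0,1]$ of $t=\exp(-\lambda e^{-\lambda t})$, and let $\beta(\lambda):=e^{-\lambda\alpha(\lambda)}$.
Set $\alpha(\infty):=1$ and $\beta(\infty):=0$.

\begin{thm}\label{thm:asymptotics}
  Let $p$ and $q$ depend on $d$ in such a way that $\Lambda\to\lambda\in[0,\infty]$ as $d\to\infty$. Then
  \[ \frac{D_d(p,q)}{(1-q)^d}\longrightarrow \alpha(\lambda)-\beta(\lambda). \]
\end{thm}

The factor $(1-q)^d$ is the probability that the first player cannot move to a target at once.

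\subsection{Background}

The percolation game was introduced in \cite{HMM}.
Besides the planar theorem, that paper proves that the trapping game has draws on certain other directed graphs, such as the even sublattice of $\Z^d$, $d\ge3$, with moves $e_d\pm e_i$ for $i<d$.
The proof identifies the game recursion with a Glauber dynamics for the hard-core model in one dimension less.
This requires a symmetry between incoming and outgoing moves, which the standard oriented lattice lacks for $d\ge3$.
The even sublattice example is balanced, so Theorem~\ref{thm:general} complements that method and does not replace it.
Later work proved the absence of draws for further planar games; see \cite{BKPR,CMP}.
To our knowledge, no $d$ and no $(p,q)\ne(0,0)$ were known for which $D_d(p,q)>0$.

Much more is known on trees.
Holroyd and Martin \cite{HM} studied the game on a Galton--Watson tree in which a player who cannot move loses.
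For Poisson offspring of mean $\lambda$, the draw probability is $\alpha(\lambda)-\beta(\lambda)$, which is positive exactly when $\lambda>e$.
The same recursion and threshold go back to the work of Karp and Sipser \cite{KS} on matchings.
Local convergence to this tree suggests Theorems~\ref{thm:threshold} and~\ref{thm:asymptotics}.
However, a draw is not a local event, and local convergence gives only the upper bound in Theorem~\ref{thm:asymptotics}.

Our starting point is the work of Angel, Ray and Spinka \cite{ARS} on a min-max game with random edge payoffs on a regular tree.
For large degree, they compare the values of the finite games with a pattern depending only on parity, and call the vertices that disagree with it defects.
At one parity, a defect must have \emph{some} defective child.
At the other, \emph{every} child must be defective or carry a prescribed payoff.
An isoperimetric inequality shows that a cluster of defects prescribes a number of payoffs proportional to its size, and a Peierls estimate follows, uniformly in the length of the game \cite[Section~4]{ARS}.
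We carry this scheme over to $\Z^d$.

Since $\Z^d$ is amenable, the isoperimetric step has to be replaced.
We use the method that Toom \cite{Toom} invented to prove the stability of monotone cellular automata.
Lemma~\ref{lem:contour} below is a version of his contour lemma, and its inductive proof is modeled on those of Berman and Simon \cite{BS} and G\'acs \cite{Gacs}; see also \cite{SST}.
Toom contours were applied to min-max games with random terminal payoffs by Cardona-Tob\'on, Sturm and Swart \cite{CSS}.
Once the functionals in Lemma~\ref{lem:functionals} have been found, the existence of draws in Theorem~\ref{thm:draws} can also be deduced from Toom's stability theorem.
That theorem concerns small noise, whereas Theorem~\ref{thm:threshold} covers trap densities tending to one.

\medskip

As explained in \cite{HMM}, draws are closely tied to the ergodicity of a probabilistic cellular automaton.
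In our case it acts on $\{0,1\}^{\Z^{d-1}}$ as follows.
Independently for each $v$, the new state of $v$ is $1$ with probability $1-p$ if $v,v+e_1,\dots,v+e_{d-1}$ are all in state $0$, and with probability $q$ otherwise.
Start from the all-zero configuration, and identify the sets $\{x:x_1+\dots+x_d=\ell\}$ with $\Z^{d-1}$ by dropping the last coordinate.
The origin is then in state $1$ at time $t\ge1$ with probability $q+(1-p-q)r_t$, where $r_t$ is the probability that the first player loses when the $t$-th move is declared to be losing.
Along odd $t$, $r_t$ tends to the probability that the first player does not win.
Along even $t$, it tends to the probability that the first player loses.
We therefore obtain the following.

\begin{corollary}
  Under the assumptions of Theorem~\ref{thm:threshold}(ii), or if $d\ge3$ and $p+q<1/C_d$, this automaton is not ergodic.
  Started from all zeros, its density converges along odd and along even times to limits which differ by $(1-p-q)D_d(p,q)>0$.
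\end{corollary}

\subsection{Notation and formal definitions}\label{sec:def}

The \textbf{level} of $x\in\Z^d$ is $|x|:=x_1+\dots+x_d$, and its \textbf{children} are the sites $x+e_i$.
We write $\|x\|_1$ for the $\ell_1$ norm, and $\Z_+^d$ for the set of sites with non-negative coordinates.
The remaining notation is needed only for Theorems~\ref{thm:threshold} and~\ref{thm:asymptotics}.

We first remove the targets.
Let $(T_x)$ and $(O_x)$ be independent Bernoulli variables with parameters $q$ and $(1-p-q)/(1-q)$.
We take $x$ to be a target if $T_x=1$, open if $T_x=0$ and $O_x=1$, and a trap otherwise.
Call $x$ \textbf{safe} if
\[ \omega_x:=O_x\prod_{i=1}^d(1-T_{x+e_i}) \]
equals $1$. This has probability $\Lambda/d$.
\textbf{Layer} $\ell$ consists of the variables $O_x$ with $|x|=\ell$ and $1-T_x$ with $|x|=\ell+1$.
The layers are independent, and $\omega_x$ is an increasing function of layer $|x|$.
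Let $\cF_\ell$ be the $\sigma$-field generated by layers $\ell,\ell+1,\dots$.

In the \textbf{reduced game}, the players may move only to safe children, and a player who cannot move loses.
From a site with no target among its children, the original and reduced games have the same outcome.
Indeed, a safe child is then open and again has no target among its children.
An unsafe child is either a trap or lets the opponent move to a target.
The reduced game started at the origin is $\cF_1$-measurable, so its draw probability $\Delta$ satisfies
\begin{equation}\label{eq:reduction}
  D_d(p,q)=(1-q)^d\Delta .
\end{equation}

For a \textbf{horizon} $n\ge0$, set $u_n(x):=1$ when $|x|=n$. For $|x|<n$, define
\begin{equation}\label{eq:recursion}
  u_n(x):=\prod_{i=1}^d\big(1-\omega_{x+e_i}u_n(x+e_i)\big)
  \qquad\text{and}\qquad
  f_n(x):=\frac1d\sum_{i=1}^d u_n(x+e_i).
\end{equation}
Thus $u_n(x)=1$ when the player to move from $x$ loses the reduced game with no moves allowed from level $n$.
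Note that $u_n(x)$ is $\cF_{|x|+1}$-measurable and $f_n(x)$ is $\cF_{|x|+2}$-measurable.
For $0\le j\le d$, let
\[ h(j/d):=\P(\omega_{e_1}=\dots=\omega_{e_j}=0). \]
By the symmetry between the coordinates,
\begin{equation}\label{eq:one-step}
  \E[u_n(x)\mid\cF_{|x|+2}]=h(f_n(x)),\qquad |x|<n .
\end{equation}

If $n-|x|$ is even, then $u_n(x)=0$ exactly when the player to move from $x$ can force a win of the reduced game before level $n$.
If $n-|x|$ is odd, then $u_n(x)=1$ exactly when the other player can do so.
By K\"onig's lemma, a winning strategy wins within a bounded number of moves.
Hence $u_n(0)$ is non-increasing along even $n$ and non-decreasing along odd $n$, and the two limits differ by the indicator of a draw.
Since $\E f_n(0)=\E u_{n-1}(0)$ by translation invariance,
\begin{equation}\label{eq:Delta}
  \E\big[f_n(0)-h(f_n(0))\big]\downarrow\Delta\qquad\text{as $n\to\infty$ through odd values.}
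\end{equation}

We use two standard inequalities for functions of finitely many independent Bernoulli variables.
Harris's inequality \cite{Harris} states that two increasing functions have non-negative covariance.
Finner's inequality \cite{Finner} states that if $Y_1,\dots,Y_m\ge0$, and each underlying variable is an argument of at most $b$ of them, then
\begin{equation}\label{eq:finner}
  \E\prod_i Y_i\le\prod_i(\E Y_i^b)^{1/b}.
\end{equation}

\subsection{Outline of the proofs}

A winning strategy makes some move and must then cope with every reply.
On $\Z^3$, whatever the move, the reply $e_a$ makes the functional $3x_a-|x|$ increase over the round.
These three functionals sum to zero.
So the set of positions that the strategy has to handle spreads out in three directions, except near traps and targets, which we regard as errors.
In Section~\ref{sec:draws} we show that any finite set which spreads in this way has a connected subset, containing the starting point, in which a fixed fraction of the sites are well separated errors.
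A union bound then gives Theorems~\ref{thm:draws} and~\ref{thm:general}.

Near the threshold of Theorem~\ref{thm:threshold}, unsafe sites are far too common to be treated as errors.
We work instead with the averages $f_n$, and now call a site an error if the average there is far from its conditional mean.
In Section~\ref{sec:concentration} we show that errors have stretched exponentially small probability in $d$, and that away from them $f_n$ follows a spatially averaged version of the Poisson tree recursion.

For $\Lambda<e$ this recursion is a contraction.
In Section~\ref{sec:no-draws} we use this to show that paths of drawn sites are subcritical.
For $\Lambda>e$ it has an attracting orbit of period two, which serves as the parity pattern.
A defect is a site on an even level whose average is too low for this pattern.
In Section~\ref{sec:above} we show that a defect which is not an error is followed by further defects, even if any small set of directions is forbidden.
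Hence the defects spread, and the Peierls estimate applies again.
It is important here that the constant in that estimate is explicit, and that it only involves separated errors, since nearby errors are dependent.

\section{Draws for $d\ge3$}\label{sec:draws}

In this section we prove Theorem~\ref{thm:general}, and with it Theorem~\ref{thm:draws}.
We state the Peierls estimate in a form that will also serve for large $d$.

Let $\cS$ be a move set, and let $\cN\supset\cS$ be a finite subset of $\Z^d$ with $\cN=-\cN$.
A set $X\subset\Z^d$ is \textbf{separated} if $x-y\notin\cN$ for all distinct $x,y\in X$.
Let $k\ge2$ and $K\ge1$, and let $L_1,\dots,L_k$ be linear functionals on $\R^d$ such that
\[ L_1+\dots+L_k=0\qquad\text{and}\qquad |L_a(w)|\le K\quad\text{for all $a$ and all $w\in\cN$}. \]
Given $E\subset\Z^d$, we say that a set $B$ \textbf{spreads outside} $E$ if for every $x\in B\setminus E$ and every $a\in\{1,\dots,k\}$ there is $w\in\cS$ with $x+w\in B$ and $L_a(w)\ge1$.

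\begin{prop}\label{prop:peierls}
  Let $E$ be a random subset of $\Z^d$ such that $\P(X\subset E)\le\xi^{|X|}$ for every finite separated set $X$. Then
  \[ \P(\text{some finite set containing $0$ spreads outside $E$})\le 2\xi\,(2|\cN|^2)^{4kK}. \]
\end{prop}

The proof is given in Section~\ref{sec:contours}.
The next lemma supplies the functionals for the game.

\begin{lemma}\label{lem:functionals}
  If a move set $M$ is not balanced, then there are $k\ge2$ linear functionals $L_1,\dots,L_k$ with sum zero such that $\min_M L_a+\max_M L_a\ge1$ for every $a$.
\end{lemma}

For $M=\{e_1,\dots,e_d\}$ with $d\ge3$ one can be explicit.
Split $\{1,\dots,d\}$ into non-empty sets $J_1,J_2,J_3$ and take
\begin{equation}\label{eq:three}
  L_a(x):=3\sum_{i\in J_a}x_i-|x|,\qquad a=1,2,3.
\end{equation}
These have minimum $-1$ and maximum $2$ on $M$.

\begin{proof}
  Let $g(L):=\min_M L+\max_M L$.
  This function is continuous, odd and positively homogeneous.
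  Let $U$ be the set of all non-empty finite sums of functionals $L$ with $g(L)>0$.
  Then $U$ is non-empty, open and convex.
  If $0\in U$, we obtain the lemma by rescaling a sum which equals zero; it has at least two terms because $g(0)=0$.

  Otherwise, the separation theorem gives $z\ne0$ with $L(z)>0$ for all $L\in U$.
  If $L(z)=0$, then neither $L$ nor $-L$ lies in $U$, so $g(L)=0$, that is, $\max_M L=\max_M(-L)$.
  The functionals vanishing on $z$ are precisely the functionals on $\R^d/\R z$.
  Thus the image of $\conv M$ in this quotient has an even support function, and so it is symmetric about the origin.
  This contradicts the assumption on $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general} assuming Proposition~\ref{prop:peierls}]
  Let $\cS:=M+M$ and $M':=\{0\}\cup M\cup\cS$, and let $\cN:=M'-M'$.
  Take $L_1,\dots,L_k$ from Lemma~\ref{lem:functionals}, and let $K\ge1$ bound their absolute values on $\cN$.
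  Let $E$ be the set of $x$ for which some site of $x+M'$ is not open.
  If $X$ is separated, the sets $x+M'$ with $x\in X$ are disjoint.
  So the assumption of Proposition~\ref{prop:peierls} holds with $\xi=|M'|(p+q)$.

  Suppose that the first player has a winning strategy, and fix one.
  Let $B$ be the set of sites at which it is the first player's turn in some play that follows this strategy.
  Then $0\in B$, and $B$ is finite by K\"onig's lemma.
  We claim that $B$ spreads outside $E$.
  Let $x\in B\setminus E$ and fix $a$.
  In a play reaching $x$, the strategy makes some move $m\in M$.
  Let the second player reply with a move $m'\in M$ that maximizes $L_a$.
  Both $x+m$ and $x+m+m'$ are open, so $x+m+m'\in B$. Moreover,
  \[ L_a(m+m')\ge\min_M L_a+\max_M L_a\ge1. \]
  This proves the claim.
  By Proposition~\ref{prop:peierls}, the first player wins with probability at most $C(p+q)$, where $C$ depends only on $M$.

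  Now fix $m\in M$.
  If the second player wins, then either the site $m$ is a trap, or the player to move from $m$ has a winning strategy.
  By translation invariance, this has probability at most $p+C(p+q)$.
  The theorem follows with $C_M=2C+1$.
\end{proof}

\begin{remark}
  The same proof applies to the mis\`ere trapping game mentioned in \cite{HMM}, in which only moves to open sites are allowed and a player who cannot move wins.
  Hence this game also has draws on $\Z^d$ for all $d\ge3$ and small $p$.
\end{remark}

\subsection{Contours}\label{sec:contours}

The following deterministic lemma takes the place of an isoperimetric inequality.
A \textbf{sink} of a directed graph is a vertex with no out-neighbor, and $s(A)$ denotes the number of sinks of the graph that lie in $A$.
Connectivity always refers to the underlying undirected graph.

\begin{lemma}\label{lem:contour}
  Let $k\ge2$ and $K\ge1$.
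  Consider a finite acyclic directed graph, and real functions $L_1,\dots,L_k$ on its vertices with $L_1+\dots+L_k=0$, each of which changes by at most $K$ along any edge.
  Suppose that for every $a$, every vertex $v$ which is not a sink has an out-neighbor $w$ such that $w$ is a sink or $L_a(w)\ge L_a(v)+1$.
  Then every vertex lies in a connected set $A$ with $|A|\le4kK\,s(A)$.
\end{lemma}

\begin{proof}
  Let $\tilde L_a(v):=L_a(v)+(K+1)\1_{\{v\text{ is a sink}\}}$.
  If $v$ is not a sink, then $\sum_a\tilde L_a(v)=0$, every out-neighbor $w$ of $v$ has $\tilde L_a(w)\ge\tilde L_a(v)-K$, and some out-neighbor $\nu_a(v)$ has
  \begin{equation}\label{eq:gain}
    \tilde L_a(\nu_a(v))\ge\tilde L_a(v)+1.
  \end{equation}
  Call a set \emph{closed} if it contains all out-neighbors of its elements.
  We claim that for every connected closed set $H$ and all $v_1,\dots,v_k\in H$, not necessarily distinct, there is a connected $A\subset H$ containing $v_1,\dots,v_k$ such that
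  \begin{equation}\label{eq:induction}
    |A|+\sum_a\tilde L_a(v_a)\le 4kK\,s(A)-(kK+1).
  \end{equation}
  The lemma follows by taking all $v_a$ equal to the given vertex and $H$ to be its component, as the sum in \eqref{eq:induction} is then non-negative.

  We prove the claim by induction on $|H|$.
  If $|H|=1$, its element is a sink, and we take $A=H$.
  Then \eqref{eq:induction} reads $1+k(K+1)\le3kK-1$, which holds since $k\ge2$ and $K\ge1$.

  Suppose that $|H|>1$.
  By acyclicity, some $v\in H$ has no in-neighbor in $H$.
  Since $H$ is connected, $v$ is not a sink.
  Each component of $H\setminus\{v\}$ is closed and contains an out-neighbor of $v$.
  Set $v_a':=\nu_a(v)$ if $v_a=v$, and $v_a':=v_a$ otherwise.
  Let $H_1,\dots,H_t$ be the components of $H\setminus\{v\}$ that contain at least one of the $v_a'$.

  If $t=1$, let $A'$ be given by the induction hypothesis for $H_1$ and $v_1',\dots,v_k'$.
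  If no $v_a$ equals $v$, take $A=A'$.
  Otherwise take $A=A'\cup\{v\}$.
  This set is connected, and \eqref{eq:gain} pays for the additional vertex.

  If $t\ge2$, choose an out-neighbor $w_j\in H_j$ of $v$ for each $j$.
  Set $v_a^j:=v_a'$ if $v_a'\in H_j$, and $v_a^j:=w_j$ otherwise.
  Let $A_j$ be given by the induction hypothesis for $H_j$ and $v_1^j,\dots,v_k^j$.
  Some $v_a'$ lies outside $H_j$, so $w_j\in A_j$.
  Therefore $A:=\{v\}\cup A_1\cup\dots\cup A_t$ is connected, and it contains all the $v_a$.
  For each $a$, exactly $t-1$ of the sets $H_j$ do not contain $v_a'$. Hence
  \[ \sum_{j}\sum_a\tilde L_a(v_a^j)
     \ge\sum_a\tilde L_a(v_a')+(t-1)\sum_a\big(\tilde L_a(v)-K\big)
     \ge\sum_a\tilde L_a(v_a)-(t-1)kK. \]
  Summing \eqref{eq:induction} over the disjoint sets $A_j$ now gives
  \begin{align*}
    |A|+\sum_a\tilde L_a(v_a)&\le 1+(t-1)kK+4kK\,s(A)-t(kK+1)\\
    &=4kK\,s(A)-(kK+1)-(t-2),
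  \end{align*}
  which completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:peierls}]
  Suppose that a finite set $B\ni0$ spreads outside $E$, and let $E'$ be a maximal separated subset of $B\cap E$.
  We define a directed graph on $B$.
  From $x\in B\setminus E$, draw an edge to each site of $(x+\cS)\cap B$.
  From $x\in(B\cap E)\setminus E'$, draw one edge to a site of $(x+\cN)\cap E'$, which exists by maximality.
  The sinks are exactly the sites of $E'$.
  A directed cycle could only use steps from the move set $\cS$, so there is none.

  By Lemma~\ref{lem:contour}, there are $m\ge1$, a set $A\ni0$ with $|A|\le4kKm$ which is connected by steps from $\cN$, and a separated set $X\subset A\cap E$ of size $m$.
  A connected set of size $r$ containing $0$ is the range of a walk of length $2r-2$ from $0$, obtained by going around a spanning tree.
  Since $|\cN|\ge2$, the number of possible pairs $(A,X)$ for a given $m$ is at most
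  \[ \sum_{1\le r\le4kKm}2^r|\cN|^{2r-2}\le Q^m,\qquad\text{where}\quad Q:=(2|\cN|^2)^{4kK}. \]
  If $Q\xi\le\frac12$, the probability in question is at most $\sum_{m\ge1}(Q\xi)^m\le2Q\xi$.
  Otherwise the bound is trivial.
\end{proof}

\section{Concentration for large $d$}\label{sec:concentration}

From now on the moves are $e_1,\dots,e_d$, and we use the notation of Section~\ref{sec:def}.
Fix a number $\Lambda_0\ge200$; for Theorem~\ref{thm:threshold} we take $\Lambda_0=200$.
We assume that $d$ is large in terms of $\Lambda_0$.
Constants, including those implicit in $O(\cdot)$ and $o(\cdot)$, may depend on $\Lambda_0$ but not on $p$ or $q$. Set
\[ \eps:=d^{-1/10},\qquad \delta:=d^{-2/9},\qquad \xi:=2e^{-\delta^2d/2}=2\exp\big(-\tfrac12d^{5/9}\big), \]
and note that $\delta=o(\eps^2)$.

On the Poisson tree, one move and one round correspond to the maps
\[ \phi(t):=e^{-\Lambda t}\qquad\text{and}\qquad G:=\phi\circ\phi \]
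on $[0,1]$. Let $\tau$ be the unique fixed point of $\phi$.
The following facts are well known; see \cite{KS,HM}.

\begin{lemma}\label{lem:tree}
  We have $0<G'\le\Lambda/e$ and $G'(\tau)=(\Lambda\tau)^2$, and $y=\Lambda\tau$ solves $ye^y=\Lambda$.
  If $\Lambda\le e$, then $\alpha(\Lambda)=\beta(\Lambda)=\tau$.
  If $\Lambda>e$, then $\alpha(\Lambda)>\tau$, and $G(t)>t$ for $\tau<t<\alpha(\Lambda)$.
\end{lemma}

\begin{proof}
  We have $G'(t)=\Lambda ye^{-y}$ with $y=\Lambda\phi(t)$, which gives the first sentence.
  It also shows that $G'=1$ at no more than two points, so that $G$ has at most three fixed points.
  If $\Lambda\le e$, then $G(t)-t$ is strictly decreasing, and $\tau$ is the only one.
  If $\Lambda>e$, then $G'(\tau)>1$.
  Since $G(0)>0$ and $G(1)<1$, there is then exactly one fixed point on each side of $\tau$, and the last assertion follows.
\end{proof}

Our first step is to compare $h$ with $\phi$.

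\begin{lemma}\label{lem:h}
  For all $t\in\{0,\frac1d,\dots,1\}$ we have $h(t)\le e^{-\Lambda t/2}$.
  If $1\le\Lambda\le\Lambda_0$, then also
  \[ |h(t)-\phi(t)|=O\Big(\frac{\log d}d\Big). \]
\end{lemma}

\begin{proof}
  Write $\omega_i:=\omega_{e_i}$ and $\sigma:=\Lambda/d$.
  Each underlying variable is an argument of at most two of the $\omega_i$.
  So \eqref{eq:finner} gives $h(j/d)\le(1-\sigma)^{j/2}$, which implies the first bound.

  For $i\ne j$, the only common argument of $\omega_i$ and $\omega_j$ is $T_{e_i+e_j}$, and $\Cov(\omega_i,\omega_j)=\sigma^2q/(1-q)$.
  Let $Y_j$ be the indicator that at least one of $\omega_1,\dots,\omega_j$ equals $1$. Then
  \[ h\big(\tfrac{j+1}d\big)=(1-\sigma)\,h\big(\tfrac jd\big)+\Cov(Y_j,\omega_{j+1}). \]
  Both $Y_j$ and $\omega_1+\dots+\omega_j-Y_j$ are increasing functions of layer $1$.
  By Harris's inequality, $0\le\Cov(Y_j,\omega_{j+1})\le j\sigma^2q/(1-q)$. Summing over $j$,
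  \[ 0\le h(j/d)-(1-\sigma)^j\le\frac{\Lambda^2q}{1-q}. \]
  If $\Lambda\ge1$, then $(1-q)^d\ge1/d$, and so $q\le(\log d)/d$.
  Finally, $|(1-\sigma)^j-e^{-\sigma j}|\le\Lambda^2/d$.
\end{proof}

Call a site $x$ with $|x|\le n-3$ an \textbf{error} for horizon $n$ if
\[ \big|f_n(x)-\E[f_n(x)\mid\cF_{|x|+4}]\big|>\delta. \]
The lattice counterpart of $G$ is the operator
\[ (\Psi f)(x):=\frac1d\sum_{i=1}^d\phi\bigg(\frac1d\sum_{j=1}^d\phi\big(f(x+e_i+e_j)\big)\bigg). \]
Since $\phi$ is decreasing, for $[0,1]$-valued $f$ we have
\begin{equation}\label{eq:sandwich}
  G\Big(\min_{i,j}f(x+e_i+e_j)\Big)\le(\Psi f)(x)\le G\Big(\max_{i,j}f(x+e_i+e_j)\Big).
\end{equation}

\begin{lemma}\label{lem:errors}
  The following hold for every horizon $n$.
  \begin{enumerate}[nosep,label=(\roman*)]
  \item Let $X$ be a finite set of sites whose levels have the same parity, with $\|x-y\|_1>8$ for all distinct $x,y\in X$.
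    The probability that all sites of $X$ are errors is at most $\xi^{|X|}$.
  \item If $1\le\Lambda\le\Lambda_0$, $|x|\le n-3$ and $x$ is not an error, then $|f_n(x)-(\Psi f_n)(x)|\le2\delta$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $r\in\{2,3\}$ and $|x|\le n-r$, and condition on $\cF:=\cF_{|x|+r+1}$.
  This fixes $u_n$ on level $|x|+r$.
  Then $u_n(x+e_i)$ is a function of variables in layers $|x|+2,\dots,|x|+r$, which are independent of $\cF$.
  These variables are attached to sites $x+z$ with
  \begin{equation}\label{eq:cone}
    z\in\Z_+^d,\qquad |z|\le4,\qquad z_i\ge1.
  \end{equation}
  Such a $z$ has at most four non-zero coordinates, so each variable is used for at most four indices $i$.
  By \eqref{eq:finner} and Hoeffding's lemma, for all real $b$,
  \[ \E\big[e^{bd(f_n(x)-\E[f_n(x)\mid\cF])}\mid\cF\big]\le\big(e^{(4b)^2/8}\big)^{d/4}=e^{b^2d/2}. \]
  This yields the tail bound for read-$4$ families (compare \cite{GLSS}): for $t>0$,
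  \begin{equation}\label{eq:tail}
    \P\big(|f_n(x)-\E[f_n(x)\mid\cF]|>t\ \big|\ \cF\big)\le2e^{-t^2d/2}.
  \end{equation}

  To prove (i), we may assume that all levels in $X$ are at most $n-3$. Let $\ell$ be the lowest of them.
  Any other level in $X$ is at least $\ell+2$, so the error events there are $\cF_{\ell+4}$-measurable.
  Given $\cF_{\ell+4}$, the error events at the sites of $X$ on level $\ell$ depend on disjoint sets of variables, by \eqref{eq:cone}.
  Each has conditional probability at most $\xi$, by \eqref{eq:tail} with $r=3$.
  Induction on the number of levels gives (i).

  To prove (ii), let $y$ be a child of $x$, so that $\cF_{|x|+4}=\cF_{|y|+3}$. By \eqref{eq:one-step},
  \[ \E[u_n(y)\mid\cF_{|y|+3}]=\E[h(f_n(y))\mid\cF_{|y|+3}]
     \quad\text{and}\quad
     \E[f_n(y)\mid\cF_{|y|+3}]=\frac1d\sum_{j}h(f_n(y+e_j)). \]
  By \eqref{eq:tail} with $r=2$, the conditional standard deviation of $f_n(y)$ is $O(d^{-1/2})$.
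  Since $\phi$ is $\Lambda_0$-Lipschitz, Lemma~\ref{lem:h} gives
  \[ \E[u_n(y)\mid\cF_{|x|+4}]=\phi\bigg(\frac1d\sum_j\phi(f_n(y+e_j))\bigg)+O(d^{-1/2}). \]
  Averaging over $y$ shows that $\E[f_n(x)\mid\cF_{|x|+4}]$ is within $\delta$ of $(\Psi f_n)(x)$, and (ii) follows.
\end{proof}

\section{No draws below the threshold}\label{sec:no-draws}

In this section we prove Theorem~\ref{thm:threshold}(i).
A drawn site of the reduced game has a safe drawn child, so a draw produces an infinite directed path of safe drawn sites.
If $\Lambda<1$, the expected number $\Lambda^n$ of safe paths of length $n$ from the origin tends to zero, and so $\Delta=0$.
We therefore assume that $1\le\Lambda\le e-\eps$. Set
\[ N:=\lceil d^{1/5}\rceil\qquad\text{and}\qquad R:=\lceil d^{2/5}\rceil . \]
Let $\cG$ be the event that $\Z_+^d$ contains no error for either of the horizons $R-1$ and $R$.
There are at most $d^R$ sites to consider, so Lemma~\ref{lem:errors}(i) gives $\P(\cG^c)\le2d^R\xi$.

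\begin{lemma}\label{lem:subcritical}
  On $\cG$, we have $\Lambda h(f_n(x))\le1-\eps/7$ for $n\in\{R-1,R\}$ and all $x\in\Z_+^d$ with $|x|<R-N$.
\end{lemma}

\begin{proof}
  Let $r_\ell$ be the maximum of $|f_n-\tau|$ over the sites of $\Z_+^d$ on level $\ell$.
  By Lemma~\ref{lem:tree}, $G$ is Lipschitz with constant $\Lambda/e\le1-\eps/3$.
  Hence \eqref{eq:sandwich} and Lemma~\ref{lem:errors}(ii) give
  \[ r_\ell\le(1-\eps/3)\,r_{\ell+2}+2\delta,\qquad 0\le\ell\le n-3. \]
  For $\ell<R-N$ this can be iterated at least $N/3$ times, and we obtain
  \[ r_\ell\le e^{-\eps N/9}+6\delta/\eps=o(\eps). \]
  Lemma~\ref{lem:h} then shows that $\Lambda h(f_n(x))\le\Lambda\tau+o(\eps)$.
  Finally, $\Lambda\tau=\sqrt{G'(\tau)}\le1-\eps/6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(i)]
  For each $j$, let $n_j\in\{R-1,R\}$ have the same parity as $j$.
  Call a directed path $0=x_0,x_1,\dots,x_R$ \emph{live} if $x_1,\dots,x_R$ are safe and $u_{n_j}(x_j)=1$ for all $0\le j<R-N$.
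  Recall that $u_n(x)=1$ whenever $x$ is drawn and $n-|x|\ge0$ is even.
  So if the origin is drawn, there is a live path with a drawn endpoint.
  Whether a path is live depends only on layers $1,\dots,R$, while the outcome from its endpoint is $\cF_{R+1}$-measurable.
  Writing $W$ for the number of live paths, we conclude that
  \[ \Delta\le\Delta\cdot\E W . \]
  It thus suffices to show that $\E W<1$.

  Fix a path. For $R-N\le j<R$, let $A_j$ be the event that $x_{j+1}$ is safe. For $0\le j<R-N$, let
  \[ A_j:=\big\{\omega_{x_{j+1}}=1,\ u_{n_j}(x_j)=1,\ \Lambda h(f_{n_j}(x_j))\le1-\eps/7\big\}. \]
  Each $A_j$ is $\cF_{j+1}$-measurable.
  By Lemma~\ref{lem:subcritical}, all of them occur if the path is live and $\cG$ holds.
  In the first range of $j$ we have $\P(A_j\mid\cF_{j+2})=\Lambda/d\le e/d$.
  In the second range, the last condition in $A_j$ is determined by $\cF_{j+2}$.
  Given $\cF_{j+2}$, the first condition is increasing in layer $j+1$ and the second is decreasing.
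  Harris's inequality and \eqref{eq:one-step} bound the conditional probability of these two by $\frac\Lambda d\,h(f_{n_j}(x_j))$.
  Hence $\P(A_j\mid\cF_{j+2})\le(1-\eps/7)/d$.

  Multiplying these bounds and summing over the $d^R$ paths gives
  \[ \E W\le e^N(1-\eps/7)^{R-N}+2d^{2R}\xi . \]
  Both terms tend to zero, since $N=o(\eps R)$ and $R\log d=o(d^{5/9})$.
\end{proof}

\section{Draws above the threshold}\label{sec:above}

In this section we prove Theorem~\ref{thm:threshold}(ii) and Theorem~\ref{thm:asymptotics}.
For odd $n$, we have $f_n=1$ on the even level $n-1$.
The key proposition says that a high value survives all the way to the origin, however large $n$ is.

\begin{prop}\label{prop:persistence}
  Let $\theta\in[0,1]$, and suppose that one of the following holds:
  \begin{enumerate}[nosep,label=(\alph*)]
  \item $1\le\Lambda\le\Lambda_0$ and $G(\theta)\ge\theta+3\delta$;
  \item $\Lambda\ge200$ and $\theta=\frac1{10}$.
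  \end{enumerate}
  Then $\P(f_n(0)<\theta)\le e^{-\sqrt d}$ for every odd $n$.
\end{prop}

\begin{proof}
  Call $x\in\Z_+^d$ a \textbf{defect} if $|x|$ is even, $|x|\le n-1$ and $f_n(x)<\theta$.
  The set $B$ of defects is finite, and all its levels are at most $n-3$.
  Let $E$ be the set of errors on even levels, and take
  \[ \cS:=\{e_i+e_j:1\le i,j\le d\}\qquad\text{and}\qquad\cN:=\{w\in\Z^d:\|w\|_1\le8\}. \]
  Then $|\cN|\le(2d+1)^8$, and by Lemma~\ref{lem:errors}(i), $E$ satisfies the assumption of Proposition~\ref{prop:peierls}.
  In each case we will find functionals with $kK=O(\delta^{-2})$ for which $B$ spreads outside $E$.
  Proposition~\ref{prop:peierls} then gives
  \[ \P(0\in B)\le\exp\big(O(d^{4/9}\log d)-\tfrac12d^{5/9}\big)\le e^{-\sqrt d}, \]
  as required.

  \emph{Case (a).}
  Let $\rho:=\delta/(1+\Lambda_0)$ and $k:=\lceil2/\rho\rceil$.
  Since $k\le d$, we can split $\{1,\dots,d\}$ into sets $J_1,\dots,J_k$ of size at most $2d/k\le\rho d$. Define
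  \[ L_a(x):=|x|-k\sum_{i\in J_a}x_i . \]
  These functionals sum to zero, and their absolute values on $\cN$ are at most $K:=8k$.
  Also, $L_a(e_i+e_j)=2$ whenever $i,j\notin J_a$.

  Let $x\in B\setminus E$ and fix $a$.
  Suppose that none of the sites $x+e_i+e_j$ with $i,j\notin J_a$ is a defect.
  For each $i\notin J_a$ we then have
  \[ \frac1d\sum_{j=1}^d\phi\big(f_n(x+e_i+e_j)\big)\le\phi(\theta)+\rho . \]
  So the $i$-th term in the average defining $(\Psi f_n)(x)$ is at least $G(\theta)-\Lambda_0\rho$.
  There are at most $\rho d$ other terms, and they are non-negative. Therefore
  \[ (\Psi f_n)(x)\ge G(\theta)-(1+\Lambda_0)\rho=G(\theta)-\delta . \]
  Lemma~\ref{lem:errors}(ii) gives $f_n(x)\ge G(\theta)-3\delta\ge\theta$, contradicting $x\in B$.
  Thus $B$ spreads outside $E$.

  \emph{Case (b).}
  Split $\{1,\dots,d\}$ into three sets $J_1,J_2,J_3$ of size at least $d/4$, and use the functionals \eqref{eq:three}, with $k=3$ and $K=16$.
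  Now $L_a(e_i+e_j)\ge1$ for all $i\in J_a$ and all $j$.

  Let $x\in B\setminus E$ and fix $a$.
  Suppose that none of the sites $z=x+e_i+e_j$ with $i\in J_a$ and $1\le j\le d$ is a defect.
  For each such $z$, the variable $\omega_z$ is independent of $\cF_{|x|+3}$, while $u_n(z)$ is $\cF_{|x|+3}$-measurable.
  By \eqref{eq:recursion}, \eqref{eq:one-step} and Lemma~\ref{lem:h}, for every $i\in J_a$,
  \[ \P\big(u_n(x+e_i)=0\mid\cF_{|x|+4}\big)\le\sum_{j=1}^d\frac\Lambda d\,h\big(f_n(x+e_i+e_j)\big)\le\Lambda e^{-\Lambda/20}\le\frac1{100}. \]
  Hence $\E[f_n(x)\mid\cF_{|x|+4}]\ge\frac15$.
  As $x$ is not an error, $f_n(x)\ge\frac15-\delta\ge\theta$, which is again a contradiction.
\end{proof}

Let us record the resulting bounds on $\Delta$.
In case (a), the function $t-\phi(t)$ is increasing and takes values in $[-1,1]$, so \eqref{eq:Delta} and Lemma~\ref{lem:h} give
\begin{equation}\label{eq:lower-a}
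  \Delta\ge\theta-\phi(\theta)-O\Big(\frac{\log d}d\Big).
\end{equation}
In case (b), for odd $n$ we have $\E u_n(0)=\E h(f_n(0))\le e^{-\Lambda/20}+e^{-\sqrt d}$.
A union bound in \eqref{eq:recursion} gives $1-\E u_{n+1}(0)\le\Lambda\,\E u_n(0)$.
Since $\E u_{n+1}(0)-\E u_n(0)\to\Delta$ along odd $n$, and $\Lambda\le d$, we get
\begin{equation}\label{eq:lower-b}
  \Delta\ge1-(1+\Lambda)e^{-\Lambda/20}-(1+d)e^{-\sqrt d}\qquad\text{for }\Lambda\ge200.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(ii)]
  By \eqref{eq:reduction}, we need to show that $\Delta>0$.
  For $\Lambda\ge200$ this follows from \eqref{eq:lower-b}, so let $e+\eps\le\Lambda\le200$.
  The solution $y$ of $ye^y=\Lambda$ is increasing in $\Lambda$, with value $1$ and derivative $\frac1{2e}>\frac16$ at $\Lambda=e$.
  By Lemma~\ref{lem:tree}, $\Lambda\tau\ge1+\eps/6$, and hence $G'(\tau)\ge1+\eps/3$ and $\tau\le1/e$.

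  Let $C\ge1$ bound $|G''|$ on $[0,1]$ for all $\Lambda\le200$, and set $\theta:=\tau+\eps/(3C)\le1$.
  By Taylor's theorem,
  \[ G(\theta)-\theta\ge\frac{\eps^2}{9C}-\frac{\eps^2}{18C}\ge3\delta . \]
  So \eqref{eq:lower-a} applies.
  Since $\phi(\theta)\le\tau$, it gives $\Delta\ge\eps/(3C)-O((\log d)/d)>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:asymptotics}}

By \eqref{eq:reduction}, we must show that $\Delta\to\alpha(\lambda)-\beta(\lambda)$.
For $\lambda<e$ this follows from Theorem~\ref{thm:threshold}(i) and Lemma~\ref{lem:tree}, and for $\lambda=\infty$ it follows from \eqref{eq:lower-b}.
Let $e\le\lambda<\infty$ and take $\Lambda_0:=\max\{200,\lambda+1\}$.
Write $\phi_\lambda$, $G_\lambda$ and $\tau_\lambda$ for $\phi$, $G$ and $\tau$ with $\lambda$ in place of $\Lambda$.

For the upper bound, fix $n=2m+1$.
By Lemma~\ref{lem:errors}(i), with probability tending to one there are no errors in $\Z_+^d$ for this horizon.
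Since $f_n=1$ on level $2m$, applying Lemma~\ref{lem:errors}(ii) and \eqref{eq:sandwich} $m$ times shows that $f_n(0)$ converges in probability to $t_m$, the $m$-th iterate of $G_\lambda$ at $1$.
By \eqref{eq:Delta} and Lemma~\ref{lem:h},
\[ \limsup_{d\to\infty}\Delta\le t_m-\phi_\lambda(t_m). \]
As $m\to\infty$, $t_m$ decreases to the largest fixed point $\alpha(\lambda)$ of $G_\lambda$.
Hence $\limsup\Delta\le\alpha(\lambda)-\beta(\lambda)$.
This settles the case $\lambda=e$, where the right-hand side is zero.

For the lower bound, let $\lambda>e$ and fix $\theta\in(\tau_\lambda,\alpha(\lambda))$.
Then $G_\lambda(\theta)>\theta$ by Lemma~\ref{lem:tree}, so $G(\theta)\ge\theta+3\delta$ for all large $d$.
By \eqref{eq:lower-a},
\[ \liminf_{d\to\infty}\Delta\ge\theta-\phi_\lambda(\theta). \]
Letting $\theta$ increase to $\alpha(\lambda)$ completes the proof. \qed

\section{Discussion and open problems}

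\paragraph{The critical point.}
Holroyd, Marcovici and Martin \cite{HMM} asked whether, on graphs where draws occur, the trap densities with draws form an interval.
For large $d$, Theorem~\ref{thm:threshold} confines any failure of this to a window of width $2d^{-11/10}$ around $1-e/d$.
It says nothing about the existence of draws inside the window, and we have not optimized the exponent.

\begin{problem}
  For large $d$, show that the trapping game has a single critical point $p_c$. Is $1-p_c=e/d+O(d^{-2})$?
\end{problem}

\paragraph{Low dimensions.}
The constant $C_d$ in Theorem~\ref{thm:draws} is explicit, but it is very large already for $d=3$.

\begin{problem}
  Find realistic bounds on the largest trap density at which draws occur on $\Z^3$.
\end{problem}

\paragraph{Balanced move sets.}
Every move set in the plane is balanced, because the odd function $g$ from the proof of Lemma~\ref{lem:functionals} must vanish somewhere on the unit circle.
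In higher dimensions, some centrally symmetric move sets are covered by the hard-core correspondence of \cite{HMM}.
Neither method appears to apply when $\conv M$ is centrally symmetric but $M$ itself is not.

\begin{problem}
  Does every move set which spans a space of dimension at least three have draws for all small $p$ and $q$?
\end{problem}

\begin{thebibliography}{BKPR22}

\bibitem[ARS26]{ARS}
O.~Angel, G.~Ray and Y.~Spinka.
A noisy min-max game on trees.
arXiv:2605.11539, 2026.

\bibitem[BKPR22]{BKPR}
D.~Bhasin, S.~Karmakar, M.~Podder and S.~Roy.
On a class of probabilistic cellular automata with size-3 neighbourhood and their applications in percolation games.
arXiv:2208.11670, 2022.

\bibitem[BS88]{BS}
P.~Berman and J.~Simon.
Investigations of fault-tolerant networks of computers.
In \emph{Proc.\ 20th ACM Symposium on Theory of Computing}, 66--77, 1988.

\bibitem[CMP25]{CMP}
J.~Casse, I.~Marcovici and M.~Poutrel.
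Ergodicity of the hard-core PCA with a random walk method.
arXiv:2506.18632, 2025.

\bibitem[CSS24]{CSS}
N.~Cardona-Tob\'on, A.~Sturm and J.~M.~Swart.
A min-max random game on a graph that is not a tree.
arXiv:2409.02660, 2024.

\bibitem[Fin92]{Finner}
H.~Finner.
A generalization of H\"older's inequality and some probability inequalities.
\emph{Ann.\ Probab.}, 20:1893--1901, 1992.

\bibitem[G\'ac95]{Gacs}
P.~G\'acs.
A new version of Toom's proof.
Technical report, Boston University, 1995.

\bibitem[GLSS15]{GLSS}
D.~Gavinsky, S.~Lovett, M.~Saks and S.~Srinivasan.
A tail bound for read-$k$ families of functions.
\emph{Random Structures Algorithms}, 47:99--108, 2015.

\bibitem[Har60]{Harris}
T.~E.~Harris.
A lower bound for the critical probability in a certain percolation process.
\emph{Proc.\ Cambridge Philos.\ Soc.}, 56:13--20, 1960.

\bibitem[HM21]{HM}
A.~E.~Holroyd and J.~B.~Martin.
Galton--Watson games.
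\emph{Random Structures Algorithms}, 59:495--521, 2021.

\bibitem[HMM19]{HMM}
A.~E.~Holroyd, I.~Marcovici and J.~B.~Martin.
Percolation games, probabilistic cellular automata, and the hard-core model.
\emph{Probab.\ Theory Related Fields}, 174:1187--1217, 2019.

\bibitem[KS81]{KS}
R.~M.~Karp and M.~Sipser.
Maximum matchings in sparse random graphs.
In \emph{Proc.\ 22nd IEEE Symposium on Foundations of Computer Science}, 364--375, 1981.

\bibitem[SST22]{SST}
J.~M.~Swart, R.~Szab\'o and C.~Toninelli.
Peierls bounds from Toom contours.
arXiv:2202.10999, 2022.

\bibitem[Too80]{Toom}
A.~L.~Toom.
Stable and attractive trajectories in multicomponent systems.
In \emph{Multicomponent Random Systems}, 549--575. Dekker, 1980.

\end{thebibliography}

\end{document}
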